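\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bfeta}{\boldsymbol{\eta}}
\newcommand{\bfzeta}{\boldsymbol{\zeta}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{A H\"ormander theorem for stochastic Hamilton--Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider fully nonlinear degenerate parabolic equations with several noises, whose Hamiltonians depend on space and grow superlinearly in the gradient. With smooth noise, solutions can lose continuity in finite time. We prove that with Brownian or fractional Brownian noise, and more generally with any rough path of exact H\"older order, the equation is globally well posed in the sense of Lions and Souganidis, provided the Hamiltonians satisfy a bracket condition of H\"ormander type. Solutions become Lipschitz at once and Wong--Zakai approximations converge. No convexity is assumed. This extends the theory of Friz, Gassiat, Lions and Souganidis for one Riemannian Hamiltonian to any number of noises. We also obtain long-time convergence under spatially inhomogeneous noise.
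\end{abstract}

\subjclass[2020]{Primary 60H15; Secondary 35D40, 60L20}
\keywords{Pathwise viscosity solutions, Rough paths, Regularization by noise}
\maketitle

\section{Introduction}

The theory of pathwise viscosity solutions was founded by Lions and Souganidis \cite{LS98,LS00}. Its basic example is
\[
du=H(Du)\circ dB ,
\]
with a smooth Hamiltonian $H$ and a Brownian motion $B$. Because the equation commutes with translations, the Lipschitz constant of $u$ cannot increase, whatever the path $B$ does. One may therefore cut $H$ off at large gradients, and the solutions driven by smooth approximations of $B$ converge. The theory was designed (see the notes \cite{So}) for much more general problems, among them
\begin{equation}\label{eq:main}
du=F(x,u,Du,D^2u)\,dt+\sum_{i=1}^d H_i(x,Du)\,d\bfeta^i\quad\text{in }(0,T)\times\R^n,\qquad u(0,\cdot)=g .
\end{equation}
Here $F$ is degenerate elliptic and $\bfeta$ is a \textit{rough path} in the sense of Lyons \cite{Ly}, for instance the Stratonovich lift of $B$. Translation invariance is now lost, and the gradient bound with it.

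When the $H_i$ are linear in the gradient, \eqref{eq:main} was solved by Caruana--Friz--Oberhauser \cite{CFO}. Lions and Souganidis treat nonlinear $H_i$ under global conditions on their derivatives up to order three. Their results, including an announced extension to several Brownian motions, are described in \cite{So}, \cite[Appendix]{SeP} and \cite{FGLS}. As the last reference points out, these conditions exclude the first example one would like to cover, the quadratic form $H(x,p)=A(x)p\cdot p$. Such Hamiltonians have been handled only for \textit{one} path and under \textit{convexity}: by Friz--Gassiat--Lions--Souganidis \cite{FGLS} when $A$ is a Riemannian metric, and for more general convex $H$ with $F=0$ by Seeger \cite{SeH} and Gassiat--Gess--Lions--Souganidis \cite{GGLS1}. To our knowledge, well-posedness has remained open already for
\begin{equation}\label{eq:model}
du=c_1(x)|Du|^2\circ dB^1+c_2(x)|Du|^2\circ dB^2
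\end{equation}
with smooth positive $c_1,c_2$. The missing spatial estimates are also named in \cite{GGLS2} as the obstacle to a long-time theory for $x$-dependent equations.

The difficulty is a real one. The stochastic characteristics of such equations can explode almost surely. If $B$ is replaced by a smooth path, \eqref{eq:model} may have no continuous solution at all. So there can be no gradient estimate that is uniform on bounded sets of rough paths.

We show in this paper that \textit{the irregularity of the noise itself supplies the gradient bound}. In \textbf{Section \ref{sec:grad}} we prove a Lipschitz estimate for smooth paths that oscillate enough down to a small scale. The proof is a Bernstein argument with a penalty term, and the penalty is found by solving an anticipating control problem along the characteristics. In \textbf{Section \ref{sec:wp}} we deduce the main result, Theorem \ref{thm:main}. \textbf{Section \ref{sec:stoch}} contains the stochastic consequences and the examples just mentioned. There are two conclusions.

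(I) Equation \eqref{eq:main} is globally well posed for any number of noises and for smooth, possibly nonconvex Hamiltonians of any order $m>1$, under a bracket condition. For periodic quadratic forms the condition says that \textit{the $H_i$ and their iterated Poisson brackets have no common zero with $p\ne0$}. It holds in particular for \eqref{eq:model}.

(II) Bounded uniformly continuous data become Lipschitz immediately, with a bound that depends on the data only through their supremum norm. Regularizing effects of this kind were found by Gassiat--Gess \cite{GG} and Lions--Souganidis \cite{LS20} for one path and a convex Hamiltonian independent of $x$. We use ours to prove convergence to constants on the torus for a class of equations with several spatially inhomogeneous noises, a setting left open in \cite{GGLS2}.

\section{Notation}

Repeated noise indices are summed. We write $\langle p\rangle=(1+|p|^2)^{1/2}$ and $w_{s,t}=w_t-w_s$, and $\Lip$ is the Lipschitz constant in space. The norm of $C^l_b$ is the largest of the supremum norms of the derivatives of order at most $l$, with operator norms on derivatives.

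For $\alpha\in(0,1)$, $\mathcal C^{0,\alpha}$ is the space of geometric $\alpha$-H\"older rough paths over $\R^d$ on $[0,T]$. It is the closure of the lifted smooth paths in the inhomogeneous metric $\rho_\alpha$, and $\|\cdot\|_\alpha$ is the homogeneous norm; see \cite{FV}. Smooth paths are identified with their lifts.

\begin{definition}
Let $\beta\in(0,1)$. A rough path $\bfeta$ has \textit{exact order $\beta$} if it belongs to $\mathcal C^{0,\alpha}$ for all $\alpha<\beta$, and if for each $\theta>\beta$ there is $c>0$ such that $\osc_J(e\cdot\eta)\ge c|J|^\theta$ for all intervals $J\subset[0,T]$ and all unit vectors $e$.
\end{definition}

The second requirement is the H\"older roughness of Hairer--Pillai \cite{HP}. We use it through the matrix
\[
\Gamma_J(w)=\frac1{|J|}\int_J(w_t-\bar w_J)\otimes(w_t-\bar w_J)\,dt,\qquad \bar w_J=\frac1{|J|}\int_Jw_t\,dt .
\]
If $\bfeta$ has exact order $\beta$, then by H\"older continuity $|e\cdot(\eta-\bar\eta_J)|\ge c|J|^\theta/4$ on a subinterval of $J$ of length $c'|J|^{\theta/\alpha}$. Hence $\Gamma_J(\eta)\ge c''|J|^{2\theta+\theta/\alpha-1}\,\mathrm{Id}$, and this exponent tends to $2\beta$ as $\alpha,\theta\to\beta$. So for all $\alpha<\beta<\theta$ there is $K$ with
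\begin{equation}\label{eq:K}
\|\bfeta\|_\alpha\le K/2,\qquad \Gamma_J(\eta)\ge 2K^{-2}|J|^{2\theta}\,\mathrm{Id}\quad\text{for all }J\subset[0,T].
\end{equation}
We denote by $\mathcal R_T(\alpha,\theta,K,r)$ the set of \textit{smooth} paths $w$ on $[0,T]$ such that $\|w\|_\alpha\le K$ and $\Gamma_J(w)\ge K^{-2}|J|^{2\theta}\,\mathrm{Id}$ whenever $|J|\ge r$.

Define
\[
V_i=D_xH_i\cdot D_p-D_pH_i\cdot D_x,\qquad G_i=H_i-p\cdot D_pH_i,\qquad G_{jI}=V_jG_I ,
\]
where $I$ is a nonempty word in the letters $1,\dots,d$, of length $|I|$. The characteristics $Z_{s,t}=(X_{s,t},P_{s,t})$ and the action $S_{s,t}$ are the functions of $(x,p)$ that solve
\begin{equation}\label{eq:char}
d_tZ=V_i(Z)\,d\bfeta^i,\qquad d_tS=G_i(Z)\,d\bfeta^i,\qquad Z_{s,s}=\mathrm{id},\quad S_{s,s}=0 .
\end{equation}
Their standard properties are listed in Lemma \ref{lem:flow}.

We fix $m>1$ and $\beta\in(0,1)$, put $a=(m-1)/\beta$, and make the following assumptions.
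\begin{itemize}
\item[(H1)] The $H_i$ are smooth and $|D_x^jD_p^lH_i(x,p)|\le C_{j,l}\langle p\rangle^{m-l}$ for all $j,l\ge0$.
\item[(H2)] There are $k\ge1$ and $c_1,R_1>0$ such that
\[
\max_{1\le|I|\le k}\frac{|G_I(x,p)|}{|p|^{1+|I|(m-1)}}\ge c_1\qquad\text{for }x\in\R^n,\ |p|\ge R_1 .
\]
\item[(F)] $F(x,z,p,A)=\inf\sup\{\tr(\sigma\sigma^T(x,p)A)+f(x,z,p)\}$. The infimum and supremum run over two parameters of the locally Lipschitz functions $\sigma,f$. Uniformly in these parameters, $|\partial_zf|\le C_0$ and
\begin{gather*}
|\sigma|+|D_x\sigma|+\langle p\rangle|D_p\sigma|\le C_0\langle p\rangle^{a/2},\\
|f(x,0,p)|+|D_xf|+\langle p\rangle|D_pf|\le C_0\langle p\rangle^{1+a}.
\end{gather*}
\end{itemize}
The case $F=0$ is allowed. All constants below may depend on $n,d,T$ and on the constants in these assumptions.

The second order term will be handled by the following observation. Suppose that two symmetric matrices satisfy
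\begin{equation}\label{eq:matrix}
Ae\cdot e-\tilde A\tilde e\cdot\tilde e\le \frac2\eps|e-\tilde e|^2+4\eps(|e|^2+|\tilde e|^2)\qquad\text{for all }e,\tilde e\in\R^n,
\end{equation}
and that $|\sigma|,|\tilde\sigma|\le C$ and $|\sigma-\tilde\sigma|\le C\eps$ in Hilbert--Schmidt norm. Summing over columns gives
\begin{equation}\label{eq:trace}
\tr(\sigma\sigma^TA)-\tr(\tilde\sigma\tilde\sigma^T\tilde A)\le10\,C^2\eps .
\end{equation}

\section{Gradient bounds for smooth paths}\label{sec:grad}

In this section $w$ is smooth, and we study viscosity solutions, in the classical sense \cite{CIL}, of
\begin{equation}\label{eq:smooth}
\partial_tu=F(x,u,Du,D^2u)+H_i(x,Du)\,\dot w^i .
\end{equation}

\begin{theorem}\label{thm:grad}
Assume \textup{(H1), (H2), (F)}. There are exponents $0<\alpha<\beta<\theta$, depending only on $m,\beta,k$, with the following property. For all $K,M_0$ there are $L_0,C$ such that, whenever
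\[
L\ge L_0,\qquad w\in\mathcal R_T(\alpha,\theta,K,L^{-a-1}),\qquad \|g\|_\infty\le M_0,\qquad \Lip g\le L/2,
\]
equation \eqref{eq:smooth} has a solution $u\in BUC([0,T]\times\R^n)$ with $u(0)=g$ and
\[
\|u\|_\infty\le C,\qquad \Lip u(t)\le\min\big(L,\,Ct^{-1/a}\big)\quad\text{for }0<t\le T .
\]
\end{theorem}

\begin{remark}
Here is the idea, for $F=0$. Along a characteristic of a smooth solution, the increments of $u$ are those of $S$. For a control $\mu$ with $\mu_0=0$, the penalty $\int\mu\,dS$ is therefore at most $2\|u\|_\infty\int|\dot\mu|$ on that characteristic, which is negligible at large gradients. On the other hand, $\mu$ may depend on the whole path $w$. It can be chosen so that $\int\mu\,dS$, as a function of $(x,p)$, is close to a multiple of any given $G_I$. Under (H2) these two facts rule out large gradients. Viscosity solutions do not follow characteristics, but the argument survives if the Bernstein function is kept convex in $p$ at all times.
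\end{remark}

\subsection{An anticipating control problem}

Fix $\alpha_0<\beta<\theta_0$ with $\theta_0<\min(1,2\alpha_0)$ and $\lfloor1/\alpha_0\rfloor=\lfloor1/\beta\rfloor$.

\begin{lemma}\label{lem:control}
There is $N=N(\alpha_0,\theta_0,k)\ge1$ with the following property. Let $0<\tau\le1$ and $w\in\mathcal R_\tau(\alpha_0,\theta_0,K,\tau^N/2)$. For words $I$ with $0\le|I|\le k$, let $Y^I$ be smooth paths on $[0,\tau]$ in a Banach space, with $\|Y^I_t\|\le K$, $\|Y^I_{s,t}\|\le K|t-s|^{\alpha_0}$ and
\begin{equation}\label{eq:controlled}
\|Y^I_{s,t}-Y^{jI}_sw^j_{s,t}\|\le K|t-s|^{2\alpha_0}\qquad\text{for }s\le t,\ |I|<k .
\end{equation}
Then for each $I$ with $1\le|I|\le k$ there is a smooth $\mu:[0,\tau]\to\R$ such that $\mu_0=0$,
\[
|\mu|\le C\tau,\qquad|\dot\mu|\le C\tau^{-N},\qquad
\sup_{t\le\tau}\Big\|\int_0^t\mu_s\,dY^\emptyset_s-\frac1\tau\int_0^tY^I_s\,ds\Big\|\le C\tau .
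\]
The constant $C$ depends on $K$ but not on $\tau$ or $w$.
\end{lemma}

\begin{remark}
Diehl--Friz--Gassiat \cite[Section 3.3]{DFG} observed that a control placed in front of a path of infinite variation can produce any displacement at once. The lemma is a quantitative and iterated form of this fact. It is dual in nature to the deterministic Norris lemma of \cite{HP}.
\end{remark}

\begin{proof}
We remove the letters of the word one at a time. Let $|I|<k$, let $j$ be a letter, and let $\nu$ be a measurable function with $|\nu|\le Q$. Divide $[0,\tau]$ into intervals $J=[s,s+h]$ of equal length $h\ge\tau^N/2$. On each of them set
\[
\pi_J(t)=\frac1h\,\Gamma_J(w)^{-1}e_j\cdot(w_t-\bar w_J),\qquad \nu'(t)=\Big(\int_J\nu\Big)\pi_J(t),
\]
where $e_j$ is the $j$-th basis vector. The definition of $\Gamma_J$ and Cauchy--Schwarz give
\[
\int_J\pi_J=0,\qquad\int_J\pi_J(t)\,w_{s,t}\,dt=e_j,\qquad\int_J|\pi_J|\le(\Gamma_J^{-1}e_j\cdot e_j)^{1/2}\le Kh^{-\theta_0},
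\]
and also $|\pi_J|\le Ch^{-3}$. By \eqref{eq:controlled}, $\|\int_J\pi_JY^I-Y^{jI}_s\|\le Ch^{2\alpha_0-\theta_0}$. Therefore
\[
\Big\|\int_J\nu'Y^I-\int_J\nu Y^{jI}\Big\|\le CQh\,(h^{2\alpha_0-\theta_0}+h^{\alpha_0}),\qquad
\int_J\nu'=0,\qquad\int_J|\nu'|\le CQh^{1-\theta_0}.
\]
Sum over the intervals contained in $[0,t]$, and use the last bound on the one that is cut by $t$. With $\varsigma=\min(2\alpha_0-\theta_0,1-\theta_0)\in(0,\alpha_0)$ we get
\begin{equation}\label{eq:step}
\sup_t\Big\|\int_0^t\nu'Y^I-\int_0^t\nu Y^{jI}\Big\|+\sup_t\Big|\int_0^t\nu'\Big|\le CQh^\varsigma,\qquad|\nu'|\le CQh^{-2}.
\end{equation}

Put $b_0=1$, $b_{l+1}=b_l+2(b_l+1)/\varsigma$ and $N=b_k$. Start from the word $I$ of the statement and from $\nu\equiv1/\tau$. At step $l=0,1,\dots$ we have $Q\le C\tau^{-b_l}$. We choose $h$ between $\frac12\tau^{(b_l+1)/\varsigma}$ and $\tau^{(b_l+1)/\varsigma}$ so that $\tau/h$ is an integer. Then $h\ge\tau^N/2$, the error in \eqref{eq:step} is at most $C\tau$, and $|\nu'|\le C\tau^{-b_{l+1}}$. After $|I|$ steps we have a function $\nu$ with $|\nu|\le C\tau^{-N}$ and
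\[
\sup_t\Big\|\int_0^t\nu Y^\emptyset-\frac1\tau\int_0^tY^I\Big\|+\sup_t\Big|\int_0^t\nu\Big|\le C\tau .
\]
A mollification that changes $\nu$ by at most $\tau$ in $L^1$ preserves these bounds. Finally take $\mu_t=-\int_0^t\nu$, for which $\int_0^t\mu\,dY^\emptyset=\mu_tY^\emptyset_t+\int_0^t\nu Y^\emptyset$.
\end{proof}

\subsection{A penalized Bernstein inequality}\label{ss:bern}

Let $0<\tau\le1$. Let $u$ be a continuous solution of \eqref{eq:smooth} on the time interval $[s,s+L^{-a}\tau]$, with $|u|\le M$ and $\Lip u(t)\le L$ throughout, where $L\ge\max(1,100M)$. For $t\in[0,\tau]$ set
\[
v(t,x)=L^{-1}u(s+L^{-a}t,x),\qquad\hat w_t=L^{m-1}w_{s,s+L^{-a}t}.
\]
Then $|v|\le M/L\le1/100$ and $\Lip v(t)\le1$. Fix $\hat\chi\in C_c^\infty(\R^n\setminus\{0\})$ equal to $1$ on $\mathcal A=\{1/4<|p|<2\}$, and put
\[
\hat H_i=\hat\chi(p)L^{-m}H_i(x,Lp),\qquad\hat\sigma=L^{-a/2}\sigma(x,Lp),\qquad\hat f=L^{-1-a}f(x,Lz,Lp).
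\]
Let $\hat F,\hat V_i,\hat G_I$ be built from these functions. The function $v$ solves an equation with continuous coefficients which, for gradients in $\mathcal A$, reads
\[
\partial_tv=\hat F(x,v,Dv,D^2v)+\hat H_i(x,Dv)\,\dot{\hat w}{}^i .
\]
Uniformly in $L$, the $\hat H_i$ are bounded in every $C_b^l$, and $\hat\sigma,\hat f$ and their first derivatives are bounded for $p\in\mathcal A$, $|z|\le1$. Moreover
\begin{equation}\label{eq:Gscale}
\hat G_I(x,p)=L^{-1-|I|(m-1)}G_I(x,Lp)\qquad\text{for }p\in\mathcal A .
\end{equation}

Let $\hat Z,\hat S$ be the characteristics and the action for $\hat H$ and $\hat w$. Put $\psi_0(x,p)=(|p|^2-1)/2$. Given a smooth control $\mu$, define $\psi$ by
\begin{equation}\label{eq:psi}
\psi(t,\cdot)\circ\hat Z_{0,t}=\psi_0-\int_0^t\mu_r\,d_r\hat S_{0,r}.
\end{equation}

\begin{lemma}\label{lem:bern}
Suppose that $\mu_0=0$, $|\mu|\le1$ and $\|\psi(t)-\psi_0\|_{C_b^2}\le1/100$ on $[0,\tau]$. Let $\Lip v(0)\le\ell$, where $\ell\in[9/10,1]$. Then at every point of differentiability of $v(\tau,\cdot)$,
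\[
\psi(\tau,y,Dv(\tau,y))\le\frac{\ell^2-1}2+C_1\tau+\frac{2M}L\int_0^\tau|\dot\mu| .
\]
The constant $C_1$ does not depend on $L,M,\mu$ or $w$.
\end{lemma}

The proof compares $v$ with a shifted multiple of itself. For autonomous equations this device goes back to B\'enilan--Crandall \cite{BC} and Lions \cite{Li}. Bernstein arguments by doubling of variables are due to Barles \cite{Ba}.

\begin{proof}
The function $\psi$ is uniformly convex in $p$, so $\phi(t,y,\xi)=\sup_p\{p\cdot\xi-\psi(t,y,p)\}$ is smooth. At points related by $\xi=D_p\psi$ we have $p=D_\xi\phi$, $D_y\phi=-D_y\psi$ and $\partial_t\phi=-\partial_t\psi$. Also
\[
\big|\phi-\tfrac12(|\xi|^2+1)\big|,\ |p-\xi|,\ |D_y\phi|\le\tfrac1{100},\qquad|D^2_{(y,\xi)}\phi|\le2 .
\]
Differentiating \eqref{eq:psi} gives $\partial_t\psi+(\hat V_i\psi+\mu\hat G_i)\dot{\hat w}{}^i=0$, that is,
\begin{equation}\label{eq:phit}
\partial_t\phi=\big(\xi\cdot D_x\hat H_i+D_y\phi\cdot D_p\hat H_i+\mu\hat G_i\big)(y,p)\;\dot{\hat w}{}^i .
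\end{equation}

For small $\eps>0$ put $\kappa_t=1+\eps\mu_t$ and
\[
\Delta(t,y,\xi)=\frac{\kappa_tv(t,y+\eps\xi)-v(t,y)}\eps-\phi(t,y,\xi),\qquad
\gamma(t)=\frac{\ell^2-1}2+C_1t+\frac ML\int_0^t|\dot\mu| .
\]
We claim that $\Delta\le\gamma$ for all sufficiently small $\eps$. This is true at $t=0$, where $\Delta\le\ell|\xi|-(|\xi|^2+1)/2$. It is also true when $|\xi|\notin(1/2,3/2)$, since then
\[
\Delta\le-\tfrac12(|\xi|-1)^2+\tfrac2{100}\le-0.105<-0.095\le\gamma .
\]
Suppose that the claim fails. For all small $\lambda>0$, the function $\Delta-\gamma-\lambda\langle y\rangle-\lambda/(\tau-t)$ then has a positive maximum at a point with $0<t<\tau$ and $1/2<|\xi|<3/2$. With $x=y+\eps\xi$, this is a maximum of $\kappa_tv(t,x)-v(t,y)-\Phi(t,x,y)$, where
\[
\Phi=\eps\Big(\phi\Big(t,y,\frac{x-y}\eps\Big)+\gamma(t)+\lambda\langle y\rangle+\frac\lambda{\tau-t}\Big).
\]
The theorem of sums \cite[Theorem 8.3]{CIL} provides a limiting superjet $(b,p,A)$ of $\kappa v$ at $(t,x)$ and a limiting subjet $(\tilde b,\tilde p,\tilde A)$ of $v$ at $(t,y)$, with
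\[
b-\tilde b\ge\eps(\partial_t\phi+\dot\gamma),\qquad p=D_\xi\phi,\qquad\tilde p=p-\eps D_y\phi-\eps\lambda D\langle y\rangle .
\]
Since $|D^2\phi|\le2$, the matrices can be chosen to satisfy \eqref{eq:matrix}. For small $\eps$, both $p/\kappa$ and $\tilde p$ lie in $\mathcal A$. Hence
\begin{align*}
b-\tilde b\le{}&\eps\dot\mu\,v(t,x)+\big[\kappa\hat F(x,v(t,x),p/\kappa,A/\kappa)-\hat F(y,v(t,y),\tilde p,\tilde A)\big]\\
&+\big[\kappa\hat H_i(x,p/\kappa)-\hat H_i(y,\tilde p)\big]\dot{\hat w}{}^i .
\end{align*}

The quantities $|x-y|$, $|v(t,x)-v(t,y)|$, $|p/\kappa-\tilde p|$ and $|\kappa-1|$ are at most $5\eps$, and the factor $\kappa$ in front of $\hat F$ cancels in the trace term. By \eqref{eq:trace}, the first bracket is at most $C_2\eps$, where $C_2$ depends only on the bounds for $\hat\sigma$ and $\hat f$. By Taylor's formula and \eqref{eq:phit}, the last line equals $\eps\,\partial_t\phi+O(\eps(\eps+\lambda)\|\dot{\hat w}\|_\infty)$. Dividing by $\eps$, we find
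\[
C_1\le C_2+C(\eps+\lambda)\|\dot{\hat w}\|_\infty .
\]
With $C_1=C_2+1$ this is false for small $\eps$ and $\lambda$, which proves the claim.

Now let $\eps\to0$ at a point $y$ of differentiability. This gives $\mu_\tau v+\xi\cdot Dv-\phi(\tau,y,\xi)\le\gamma(\tau)$ for every $\xi$. Take the supremum over $\xi$ and use $|\mu_\tau v|\le(M/L)\int_0^\tau|\dot\mu|$.
\end{proof}

\subsection{Decay of the Lipschitz constant}

With $N$ from Lemma \ref{lem:control}, define
\[
\delta=\frac1{2N},\qquad\iota=\frac{\min(\beta-\alpha_0,\theta_0-\beta)}{1+a/\delta},\qquad\alpha=\beta-\iota,\qquad\theta=\beta+\iota .
\]

\begin{lemma}\label{lem:decay}
There is $q\in(0,1)$, and for all $K,M$ there is $L_0\ge1$, such that the following holds. Let $L\ge L_0$ and $w\in\mathcal R_T(\alpha,\theta,K,L^{-a-1})$. Let $u$ be a continuous solution of \eqref{eq:smooth} on $[s,t]\subset[0,T]$, with $|u|\le M$ and $\Lip u\le L$ throughout.
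\begin{itemize}
\item[(a)] If $t-s=L^{-a-\delta}$, then $\Lip u(t)\le qL$.
\item[(b)] If $t-s\le L^{-a-\delta}$ and $\Lip u(s)\le0.9\,L$, then $\Lip u(t)\le0.95\,L$.
\end{itemize}
\end{lemma}

\begin{proof}
Rescale as in Section \ref{ss:bern}, with $\tau=L^a(t-s)\le L^{-\delta}$. Recall that $L^{m-1}=L^{a\beta}$. For $h\le\tau$ we have $L\le h^{-1/\delta}$, and so
\[
L^{m-1}(L^{-a}h)^\alpha=L^{a\iota}h^{\beta-\iota}\le h^{\alpha_0},\qquad
L^{m-1}(L^{-a}h)^\theta=L^{-a\iota}h^{\beta+\iota}\ge h^{\theta_0}.
\]
Thus $\hat w\in\mathcal R_\tau(\alpha_0,\theta_0,K,1/L)$. In particular, Lemma \ref{lem:flow} applies to $\hat Z,\hat S$ with exponent $\alpha_0$ and with constants independent of $L$.

(b) Take $\mu=0$. By \eqref{eq:A1}, $\psi-\psi_0=O(\tau^{\alpha_0})$ in $C_b^2$. Lemma \ref{lem:bern} with $\ell=0.9$ gives $|Dv(\tau)|^2\le0.81+C\tau^{\alpha_0}$ almost everywhere. This is at most $0.95^2$ for large $L$.

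(a) Now $\tau=L^{-\delta}$, so $\tau^N/2=L^{-1/2}/2\ge1/L$ for $L\ge4$. By Lemma \ref{lem:flow} and the flow property, the paths
\[
Y^\emptyset_r=\hat S_{0,r},\qquad Y^I_r=\hat G_I\circ\hat Z_{0,r}
\]
satisfy the hypotheses of Lemma \ref{lem:control} in $C_b^2(\R^{2n})$, with a larger $K$ that does not depend on $L$. Choose $c_0\in(0,1]$, independent of $L$, such that $c_0\|\hat G_I\|_{C_b^2}\le1/200$ for $1\le|I|\le k$. Fix such a word $I$ and a sign, and let $\mu$ be $\mp c_0$ times the control of Lemma \ref{lem:control}. By \eqref{eq:psi} and \eqref{eq:A1},
\[
\Big\|\psi(r)-\psi_0\mp c_0\frac r\tau\hat G_I\Big\|_{C_b^2}\le C\tau^{\alpha_0}\qquad\text{for }0\le r\le\tau .
\]
Also $|\mu|\le C\tau$ and $\int|\dot\mu|\le CL^{1/2}$. For large $L$, Lemma \ref{lem:bern} applies with $\ell=1$. Using it for all words and both signs, we obtain for almost every $y$, with $p=Dv(\tau,y)$,
\[
\frac{|p|^2-1}2+c_0\max_{1\le|I|\le k}|\hat G_I(y,p)|\le C\big(L^{-\delta\alpha_0}+L^{-1/2}\big).
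\]
If $|p|\ge1/2$ and $L\ge2R_1$, then by \eqref{eq:Gscale} and (H2) the maximum is at least $c_2=c_12^{-1-k(m-1)}$. For large $L$ it follows that $|p|^2\le1-c_0c_2$. So we may take $q^2=\max(1/4,1-c_0c_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grad}]
Let $u$ solve the truncated problem of Lemma \ref{lem:trunc} with $R=2L$, and put $\Lambda(t)=\Lip u(t)$. On any time interval where $\Lambda\le L$, the function $u$ solves \eqref{eq:smooth}.

We first bound $u$. Let $\Theta$ be the classical solution of $\partial_t\Theta=H_i(x,D\Theta)\dot w^i$ with $\Theta(s)=0$. By Lemma \ref{lem:flow}, it exists and satisfies $\|\Theta(t)\|_{C_b^2}\le1$ for a time that depends only on $K$. We have $|F|\le C(1+|z|)$ when $|p|,|A|\le1$. Hence, if $\dot\gamma=C(2+\gamma)$ and $\gamma(s)=\|u(s)\|_\infty$, then $\Theta+\gamma$ is a supersolution and $\Theta-\gamma$ is a subsolution. Comparison and iteration give $|u|\le M$, with $M$ depending only on $K$ and $M_0$. Take $L_0$ from Lemma \ref{lem:decay} for this $M$.

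Let $t^*$ be the supremum of the times $t\le T$ such that $\Lambda\le L$ on $[0,t]$. Since $\Lambda$ is lower semicontinuous, $\Lambda\le L$ on $[0,t^*]$. Lemma \ref{lem:decay} gives $\Lambda(t^*)<L$: use (b) if $t^*\le L^{-a-\delta}$, and (a) otherwise. By \eqref{eq:growth} this forces $t^*=T$.

Finally put $L_j=q^jL$. As long as $L_j\ge L_0$, part (a) and induction show that $\Lambda(t)\le L_j$ for $t\ge\sum_{i<j}L_i^{-a-\delta}$. This sum is at most $C_3L_j^{-a}$. Given $t>0$, let $L_*=\max(L_0,(C_3/t)^{1/a})$. If $L<L_*$, then $\Lambda(t)\le L_*$. Otherwise the largest $j$ with $L_j\ge L_*$ gives $\Lambda(t)\le L_j\le L_*/q$. In both cases $\Lambda(t)\le Ct^{-1/a}$.
\end{proof}

\section{Well-posedness for rough paths}\label{sec:wp}

Let $\bfeta$ be a geometric rough path, $t_0\in(0,T)$ and $\varphi\in C_b^2(\R^n)$. For $t$ near $t_0$, the formula
\begin{equation}\label{eq:test}
\Theta\big(t,X_{t_0,t}(x,D\varphi(x))\big)=\varphi(x)+S_{t_0,t}(x,D\varphi(x))
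\end{equation}
defines a function $\Theta$. Only bounded momenta are involved, so Lemma \ref{lem:flow} applies. It shows that $D\Theta(t,X)=P$, and that $\Theta,D\Theta,D^2\Theta$ are jointly continuous in $(t,x,\bfeta)$. For a smooth path, $\Theta$ is the classical solution of $\partial_t\Theta=H_i(x,D\Theta)\dot\eta^i$. It is then nondecreasing in $\varphi$, and this property passes to rough paths by approximation. The next definition is that of Lions--Souganidis \cite{LS98}; compare \cite[Section 3]{SeP}.

\begin{definition}
A bounded upper semicontinuous function $u$ on $[0,T)\times\R^n$ is a \textit{(pathwise viscosity) subsolution} of the equation in \eqref{eq:main} if
\[
\dot\gamma(t_0)\le F\big(x_0,u(t_0,x_0),D\varphi(x_0),D^2\varphi(x_0)\big)
\]
whenever $\Theta$ is given by \eqref{eq:test}, $\gamma\in C^1$, and $u-\Theta-\gamma$ has a local maximum at $(t_0,x_0)$. Supersolutions are defined symmetrically, and a solution is a function that is both.
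\end{definition}

For a smooth path, bounded viscosity sub- and supersolutions of \eqref{eq:smooth} satisfy this definition, because $\Theta+\gamma$ is then a classical test function.

\begin{theorem}\label{thm:main}
Assume \textup{(H1), (H2), (F)}, and let $\alpha<\beta$ be as in Theorem \ref{thm:grad}. Let $\bfeta$ have exact order $\beta$ and let $g\in BUC(\R^n)$.
\begin{itemize}
\item[(i)] Problem \eqref{eq:main} has a unique solution $u$, and $u\in BUC([0,T]\times\R^n)$. If $\underline u$ is a subsolution and $\overline u$ a supersolution with $\underline u(0)\le g\le\overline u(0)$, then $\underline u\le u\le\overline u$.
\item[(ii)] For $0<t\le T$,
\[
\Lip u(t)\le C\,t^{-\beta/(m-1)} .
\]
The constant depends on $g$ only through a bound for $\|g\|_\infty$, and on $\bfeta$ only through the constant $K$ in \eqref{eq:K}, with the exponents of Theorem \ref{thm:grad}.
\item[(iii)] Let $\bfzeta^j\to\bfeta$ in $\mathcal C^{0,\alpha}$ and $g^j\to g$ uniformly. Let $\underline u^j$ and $\overline u^j$ be sub- and supersolutions driven by $\bfzeta^j$, with $\underline u^j(0)\le g^j\le\overline u^j(0)$. Then $(\underline u^j-u)^+$ and $(u-\overline u^j)^+$ tend to zero uniformly.
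\item[(iv)] If $g$ is Lipschitz, then $\bfeta$ has a neighbourhood $\mathcal U$ in $\mathcal C^{0,\alpha}$ such that \textup{(i)} holds for every driver $\bfzeta\in\mathcal U$, smooth or not. The solutions $u^{\bfzeta}$ are uniformly Lipschitz in space, and $\|u^{\bfzeta}-u^{\bfzeta'}\|_\infty\le C\rho_\alpha(\bfzeta,\bfzeta')$ on $\mathcal U$.
\end{itemize}
\end{theorem}

\begin{remark}
(1) Parts (iii) and (iv) are Wong--Zakai theorems. Part (iii) is stated for sub- and supersolutions because the approximating problems need not be well posed. It covers their discontinuous solutions as well.

(2) For $\beta=1/2$, the growth permitted in (F) is that of the formal It\^o--Stratonovich correction $\frac12(D^2u\,D_pH_i\cdot D_pH_i+D_xH_i\cdot D_pH_i)$.

(3) The exponent in (ii) is not optimal in general; see \cite{LS20} for $H=|p|^2$. We do not treat Hamiltonians that depend on $u$.
\end{remark}

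The proof needs one more estimate, which uses neither (H2) nor roughness. It follows the method of \cite{LS98,LS00}, in which the variables are doubled with a solution of the doubled noise equation.

\begin{proposition}\label{prop:comp}
Assume \textup{(H1), (F)} and let $\alpha\in(0,1)$. Let $\bfzeta\in\mathcal C^{0,\alpha}$ and let $w$ be smooth, with $\|\bfzeta\|_\alpha,\|w\|_\alpha\le K$. Let $u$ be a subsolution driven by $\bfzeta$. Let $v$ be a bounded continuous viscosity supersolution of \eqref{eq:smooth} with $\Lip v(t)\le L$ for all $t$. Then, for $t<T$,
\[
\sup_x(u-v)^+(t,x)\le e^{C_0t}\sup_x(u-v)^+(0,x)+C\rho_\alpha(\bfzeta,w),\qquad C=C(\alpha,K,L).
\]
The same bound holds for $v-u$ if $u$ is a supersolution and $v$ a subsolution.
\end{proposition}

\begin{proof}
The two cases are symmetric, and we treat the first. Let $\rho=\rho_\alpha(\bfzeta,w)$ and $\eps\in(\rho,\rho+1)$, so that $\eps$ is bounded in terms of $K$. Characteristics are taken for the truncated Hamiltonians $H^R_i$ of the appendix, with $R=L+3$. We work on an interval $[s,s+\tau_0)\cap[0,T)$, where $\tau_0$ depends only on $\alpha,K,L$.

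\textit{Step 1: the doubled test function.} For $(y,p)\in\R^{2n}$ put
\begin{gather*}
(x_t,p_t)=Z^{\bfzeta}_{s,t}(y+\eps p,p),\qquad(y_t,\tilde p_t)=Z^w_{s,t}(y,p),\\
\xi_t=\frac{x_t-y_t}\eps,\qquad\Sigma_t=\frac{S^{\bfzeta}_{s,t}(y+\eps p,p)-S^w_{s,t}(y,p)}\eps .
\end{gather*}
As functions of $(y,p)$, the quantities $y_t-y$, $\xi_t-p$, $p_t-p$, $\tilde p_t-p$ and $\Sigma_t$ vanish for $|p|\ge2R$. They are $O((t-s)^\alpha)$ in $C_b^2$, uniformly in $\eps$. Indeed, in the two difference quotients the shift by $\eps p$ is handled by \eqref{eq:A1} and the mean value formula, and the change of path by \eqref{eq:A2} and $\rho<\eps$.

For small $\tau_0$, the map $(y,p)\mapsto(y_t,\xi_t)$ is therefore a diffeomorphism, and $|p_t-\tilde p_t|\le1$. Define
\[
\phi(t,y_t,\xi_t)=\tfrac12|p|^2+\Sigma_t,\qquad\Phi(t,x,y)=\eps\,\phi\Big(t,y,\frac{x-y}\eps\Big).
\]
After decreasing $\tau_0$ we have
\begin{equation}\label{eq:phi2}
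\big\|\phi(t)-\tfrac12|\xi|^2\big\|_{C_b^2}\le1,\qquad\Phi(s,x,y)=\frac{|x-y|^2}{2\eps}.
\end{equation}
Moreover \eqref{eq:A4} gives $D_x\Phi(t,x_t,y_t)=p_t$ and $D_y\Phi(t,x_t,y_t)=-\tilde p_t$.

\textit{Step 2: a subsolution for the smooth path.} The function
\[
U(t,y)=\max_x\{u(t,x)-\Phi(t,x,y)\}
\]
is bounded and upper semicontinuous. Let $\varphi$ be smooth, and let $U-\varphi$ have a local maximum at $(\bar t,\bar y)$, where $\bar t>s$ and $|D\varphi(\bar t,\bar y)|\le L+1$. We claim that at this point
\begin{equation}\label{eq:Usub}
b:=\partial_t\varphi-H_i(\bar y,D\varphi)\dot w^i\le F(\bar y,U,D\varphi,D^2\varphi)+C\eps .
\end{equation}

Let $\bar x$ attain the maximum that defines $U(\bar t,\bar y)$. For $\lambda>0$, let $\Psi$ be the local classical solution of $\partial_t\Psi=H_i(y,D\Psi)\dot w^i$ with $\Psi(\bar t,y)=\varphi(\bar t,y)+\lambda|y-\bar y|^2$. By Taylor's formula, $\varphi\le\Psi+\gamma$ near $(\bar t,\bar y)$, where $\gamma(t)=b(t-\bar t)+C_\lambda(t-\bar t)^2$ and $C_\lambda$ is large. So $u-\Phi-\Psi-\gamma$ has a local maximum at $(\bar t,\bar x,\bar y)$.

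The function $(\Phi+\varphi)(\bar t,\bar x,\cdot)$ has a local minimum at $\bar y$. Hence $D_y(\Phi+\Psi)=0$ and $D_y^2(\Phi+\Psi)\ge2\lambda\,\mathrm{Id}$ at that point. By the implicit function theorem, for $(t,x)$ near $(\bar t,\bar x)$ the function $\Phi+\Psi$ has a unique critical point $y(t,x)$ near $\bar y$. It is a minimum, continuous in $(t,x)$ and smooth in $x$. Let $\Theta(t,x)$ be the minimal value. Then $u-\Theta-\gamma$ has a local maximum at $(\bar t,\bar x)$.

We check that $\Theta$ is locally of the form \eqref{eq:test}. For $x$ near $\bar x$, take the pair of characteristics from Step 1 that passes through $(x,y(\bar t,x))$ at time $\bar t$. Then $p_{\bar t}=D\Theta(\bar t,x)$ and $\tilde p_{\bar t}=D\Psi(\bar t,y_{\bar t})$. Both momenta have length less than $R$, so the truncation plays no role for $t$ near $\bar t$. Thus $(y_t,\tilde p_t)$ is a characteristic of $\Psi$, and
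\[
D_y(\Phi+\Psi)(t,x_t,y_t)=-\tilde p_t+\tilde p_t=0 .
\]
It follows that $y_t=y(t,x_t)$. Along the pair, $\Phi$ changes by the difference of the two actions, and $\Psi$ changes by the action of $w$. Hence $\Theta(t,x_t)=\Theta(\bar t,x)+S^{\bfzeta}_{\bar t,t}(x,p_{\bar t})$. This is \eqref{eq:test}, once $\Theta(\bar t,\cdot)$ is extended from a neighbourhood of $\bar x$ to a function in $C_b^2$.

Let $p,A$ be the gradient and Hessian of $\Theta$ at $(\bar t,\bar x)$, and $\tilde p,\tilde A$ those of $\Psi$ at $(\bar t,\bar y)$. Since $u$ is a subsolution, $b\le F(\bar x,u(\bar t,\bar x),p,A)$. Locally $\Theta\le\Phi+\Psi$, with equality at our point, so \eqref{eq:phi2} implies \eqref{eq:matrix}. Since $|p|\le L+2$, it also implies
\[
|\bar x-\bar y|+|p-\tilde p|+|u(\bar t,\bar x)-U(\bar t,\bar y)|\le C\eps .
\]
By (F) and \eqref{eq:trace}, $b\le F(\bar y,U,D\varphi,D^2\varphi+2\lambda\,\mathrm{Id})+C\eps$. Letting $\lambda\to0$ proves \eqref{eq:Usub}.

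\textit{Step 3: conclusion.} We compare $U$ and $v$ by the classical doubling of space and time variables \cite{CIL}. Since $\Lip v\le L$, only gradients of length less than $L+1$ occur in that argument. For these, \eqref{eq:Usub} holds and the coefficients are uniformly Lipschitz, with $|\partial_zf|\le C_0$. Therefore
\[
\sup_y(U-v)^+(t,y)\le e^{C_0(t-s)}\sup_y(U-v)^+(s,y)+C\eps .
\]
By \eqref{eq:phi2}, $u\le U+\eps$ and $\sup(U-v)(s)\le\sup(u-v)(s)+\eps L^2/2$. Iterate in steps of length $\tau_0/2$ and let $\eps\downarrow\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first note a stability property. Suppose that $w^j\to\bfzeta$ in $\mathcal C^{0,\alpha}$, with $w^j$ smooth, and that bounded continuous viscosity solutions $u^j$ driven by $w^j$ converge uniformly to $u$. Then $u$ is a solution driven by $\bfzeta$.

To see this, let $u-\Theta-\gamma$ have a local maximum at $(t_0,x_0)$. Add $|x-x_0|^4/(1+|x-x_0|^4)$ to $\varphi$ and $(t-t_0)^2$ to $\gamma$. As $\Theta$ is nondecreasing in $\varphi$, the maximum becomes strict. Let $\Theta^j$ be given by \eqref{eq:test} for $w^j$. Then $u^j-\Theta^j-\gamma$ has local maxima at points $(t_j,x_j)\to(t_0,x_0)$, and there $\dot\gamma\le F(x_j,u^j,D\Theta^j,D^2\Theta^j)$. Now let $j\to\infty$. Minima are treated in the same way.

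\textit{Lipschitz data.} Take $K$ from \eqref{eq:K} and $L=\max(L_0,2\Lip g)$. The matrices $\Gamma_J$ depend continuously on the path, uniformly in $J$. So there is an open ball $\mathcal U$ around $\bfeta$ whose smooth elements lie in $\mathcal R_T(\alpha,\theta,K,L^{-a-1})$. For these, Theorem \ref{thm:grad} provides solutions $u^w$, and Proposition \ref{prop:comp} gives $\|u^w-u^{w'}\|_\infty\le C\rho_\alpha(w,w')$.

The map $w\mapsto u^w$ thus extends to a Lipschitz map $\bfzeta\mapsto u^{\bfzeta}\in BUC$ on $\mathcal U$. Each $u^{\bfzeta}$ is a solution and inherits the bounds of Theorem \ref{thm:grad}. Let $\underline u$ be a subsolution driven by $\bfzeta'\in\mathcal U$. Applying Proposition \ref{prop:comp} with $v=u^w$ and letting $w\to\bfzeta$, we get
\begin{equation}\label{eq:final}
\underline u-u^{\bfzeta}\le e^{C_0T}\sup(\underline u(0)-g)^++C(K,L)\,\rho_\alpha(\bfzeta',\bfzeta).
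\end{equation}
The symmetric bound holds for supersolutions. Taking $\bfzeta'=\bfzeta$ gives comparison and completes the proof of (iv).

\textit{General data.} Take Lipschitz functions $g_l\to g$ uniformly, with $\|g_l\|_\infty\le\|g\|_\infty$, and let $u_l$ be the solutions driven by $\bfeta$. By \eqref{eq:final} they converge uniformly to some $u\in BUC$. Each $u_l$ satisfies (ii) with the same constant, hence so does $u$. By a diagonal argument and the stability property, $u$ is a solution. For $\underline u^j$ as in (iii) and fixed $l$, \eqref{eq:final} yields
\[
\limsup_{j\to\infty}\,\sup(\underline u^j-u_l)\le e^{C_0T}\|g-g_l\|_\infty .
\]
Letting $l\to\infty$, and arguing in the same way for supersolutions, proves (iii). The comparison statement in (i), and with it uniqueness, is the case of constant sequences.
\end{proof}

\section{Stochastic equations}\label{sec:stoch}

Let $B$ be a $d$-dimensional fractional Brownian motion with Hurst parameter $\beta\in(1/4,1)$, and let $\mathbf B$ be its canonical lift \cite[Chapter 15]{FV}. For $\beta=1/2$ this is the Stratonovich lift of Brownian motion.

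\begin{corollary}\label{cor:fbm}
Assume \textup{(H1), (H2), (F)}. Almost surely, Theorem \ref{thm:main} applies to $\bfeta=\mathbf B(\omega)$ for all $T$ and all $g\in BUC(\R^n)$. The solution is adapted.
\end{corollary}

\begin{proof}
Almost surely $\mathbf B\in\mathcal C^{0,\alpha}$ for all $\alpha<\beta$. H\"older roughness is proved in \cite{HP} for $\beta\le1/2$, and the following standard argument covers every $\beta$. Let $\theta>\beta$, let $e$ be a unit vector and let $J$ be a dyadic interval of small length $h$. The small ball estimate of \cite{MR} gives
\[
\mathbb P\big(\osc_J(e\cdot B)\le2h^\theta\big)\le\exp(-ch^{-(\theta-\beta)/\beta}).
\]
Sum over all such $J$ and over $e$ in an $h^\theta$-net of the sphere, and apply Borel--Cantelli. Since $\osc_JB\le1$ for small $h$, almost surely $\osc_J(e\cdot B)\ge h^\theta$ for all unit vectors $e$ and all small dyadic $J$. Every interval contains a dyadic one of at least a quarter of its length, so $\mathbf B$ has exact order $\beta$. By uniqueness and (iii), $u(t)$ is a continuous function of $\mathbf B|_{[0,t]}$ on a set of full measure, and is therefore adapted.
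\end{proof}

\subsection{Example I, quadratic Hamiltonians}

Let $H_i=A_i(x)p\cdot p+b_i(x)\cdot p+c_i(x)$, with coefficients in $C_b^\infty$, so that (H1) holds with $m=2$. Then $G_I$ is a polynomial in $p$ of degree at most $|I|+1$. Up to sign, its part of that degree is the iterated Poisson bracket $h_I$ of the forms $h_i=A_ip\cdot p$. Thus (H2) says that, for some $k$,
\[
\inf_{x\in\R^n,\,|p|=1}\ \max_{1\le|I|\le k}|h_I(x,p)|>0 .
\]
In the periodic case, by compactness, it suffices that the $h_I$ have no common zero with $p\neq0$.

The condition holds with $k=1$ as soon as one of the $A_i$ is uniformly positive definite; the others are then arbitrary. This covers \eqref{eq:model} and any finite family of uniformly positive Riemannian metrics of class $C_b^\infty$. For Brownian noise, the drift may grow like $|Du|^3$, with no sign condition.

Brackets are needed for the planar equation
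\[
du=\big((\partial_1u)^2-(\partial_2u)^2\big)\circ dB^1+\sin(x_1)\,\partial_1u\,\partial_2u\circ dB^2 .
\]
Both forms vanish where $|p_1|=|p_2|$ and $\sin x_1=0$. Their bracket $\pm2\cos(x_1)p_1^2p_2$ does not vanish there for $p\ne0$, so Corollary \ref{cor:fbm} applies.

\subsection{Example II, long-time behaviour}

In \cite[Section 2]{GGLS2}, convergence to constants for $x$-independent equations is derived from the support theorem. It is remarked there that $x$-dependent equations would require continuity in the path and spatial equicontinuity. We now have both, and follow the same scheme.

\begin{theorem}
Assume \textup{(H1), (H2), (F)} with $\beta=1/2$, and let $B$ be a Brownian motion. Suppose that $F$ and the $H_i$ are $\mathbb Z^n$-periodic in $x$, with $H_i(x,0)=0$ and $F(x,z,0,0)=0$. Suppose also that for some $e\in\R^d$ the combination $H_e=\sum_ie_iH_i$ is positive for $p\ne0$. Then almost surely, for every continuous periodic $g$, the solution $u(t)$ converges uniformly to a constant as $t\to\infty$.
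\end{theorem}

\begin{proof}
The solution is periodic by uniqueness. Constants solve \eqref{eq:smooth}, so by Proposition \ref{prop:comp} $\max u(t)$ is nonincreasing and $\min u(t)$ is nondecreasing. Fix $M$ and $\eps\in(0,1)$. We shall find an event of positive probability, depending only on $B|_{[0,2]}$, on which $\osc u(2)\le(n+3)\eps$ for all periodic $g$ with $\|g\|_\infty\le M$. Its translates to the intervals $[2j,2j+2]$ are independent, so almost surely one of them occurs. The theorem follows by letting $\eps\to0$ and $M\to\infty$ along sequences.

Choose $K$ such that \eqref{eq:K} holds on $[0,1]$ with positive probability. On this event, Theorem \ref{thm:main}(ii) gives $\Lip u(1)\le L$ for a deterministic $L\ge1$. Let $u(1)$ attain its maximum $z_0$ at $x_0$, and put $r(x)=\operatorname{dist}(x,x_0+\mathbb Z^n)$. Consider
\[
v(t,x)=z_0-\eps-\lambda(t)r(x)^2-C_4t,\qquad0\le t\le t_1=\eps/C_4,
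\]
where $\lambda$ decreases linearly from $L^2/\eps$ to $\eps$. Then $v(0)\le u(1)$.

The function $v$ is a maximum of smooth functions. Their values, gradients and Hessians, at the points where they attain the maximum, lie in a bounded set independent of $C_4,x_0,z_0$. Choose $C_4$ so that $|F|\le C_4-1$ on this set. Then $v$ is a subsolution for the path $w_t=C_5te$, provided that
\[
|\dot\lambda|\,r^2\le1+C_5H_e(x,p)\qquad\text{whenever }|p|=2\lambda r .
\]
This is clear where $|\dot\lambda|r^2\le1$. Elsewhere $p$ stays in a compact subset of $\R^n\setminus\{0\}$, so it holds for large $C_5$.

If the increments of $\mathbf B$ on $[1,1+t_1]$ are close enough to those of $w$ in $\mathcal C^{0,\alpha}$, Proposition \ref{prop:comp} gives
\[
z_0\ge u(1+t_1)\ge v(t_1)-\eps\ge z_0-(n+3)\eps .
\]
This second event does not depend on $g$ and is independent of the first. It has positive probability by the support theorem for $\mathbf B$ \cite[Chapter 13]{FV}.
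\end{proof}

\subsection{Explicit computations in one dimension}

In the following examples $n=1$ and $F=0$.

\subsubsection{The characteristics can explode}
Take $H_1=p^2\cos x$, $H_2=p^2\sin x$ and Brownian noise. Condition (H2) holds with $k=1$, so solutions are Lipschitz at all positive times. For $Q=1/p$ one finds $V_1Q=\sin x$, $V_2Q=-\cos x$ and $(V_1^2+V_2^2)Q=-2/Q$. Along a characteristic with $P_0>0$, therefore,
\[
dQ=d\tilde B-\frac{dt}Q
\]
for a Brownian motion $\tilde B$. Hence $Q\le Q_0+\tilde B$ reaches zero, and $P$ explodes in finite time almost surely. The same happens if $P_0<0$.

\subsubsection{Roughness cannot be dropped}
Let $c\in C_b^\infty(\R)$ satisfy $|c|\le3$ and $c(x)=x$ on $[-2,2]$. Let $g$ be smooth and odd, with $g'(0)=1$, $g'$ nonincreasing on $[0,\infty)$, and $g'=0$ outside $[-1,1]$. The Hamiltonians $H_1=(4+c)p^2$ and $H_2=4p^2$ are as in \eqref{eq:model}. For the smooth path $w_t=(t,-t)$, the equation becomes
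\begin{equation}\label{eq:bad}
\partial_tu=c(x)(\partial_xu)^2 .
\end{equation}
On $0<x<2$, in the variable $y=2\sqrt x$, it reads $\partial_tu=(\partial_yu)^2$. The Hopf--Lax inequality along segments shows that a continuous viscosity solution satisfies
\[
u(t,x)\ge g(x')-(\sqrt{x'}-\sqrt x)^2/t\qquad\text{for }x,x'\in(0,2).
\]
For $t>1$, letting $x\to0$ and taking $x'$ small gives $u(t,0)>0$. The same argument on $(-2,0)$ gives $u(t,0)<0$. So no continuous solution exists beyond time $1$.

\subsubsection{Condition \textup{(H2)} cannot be dropped}
With the same $c$ and $g$, consider $du=c(x)(\partial_xu)^2\circ dB$ for a scalar Brownian motion. All the $G_I$ vanish at $x=0$. The characteristics of \eqref{eq:bad} at time $s$ are
\[
X=x(1-sg'(x))^2,\qquad P=\frac{g'(x)}{1-sg'(x)},\qquad\partial_xX=(1-sg')\big(1-s(g'+2xg'')\big).
\]
Since $xg''\le0$, they define a classical solution $\Theta(s,x)$ for $s$ in an interval $(-s_0,1)$ with $s_0>0$, and $\partial_x\Theta(s,0)=1/(1-s)$. Apply Proposition \ref{prop:comp} with $v=\Theta(w_t,\cdot)$ and let $w\to B$. It shows that any solution equals $\Theta(B_t,\cdot)$ until $B$ leaves $(-s_0,1)$. With positive probability $B$ leaves through $1$, and then the gradient blows up.

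\section{Appendix: Characteristics and truncated equations}

We state the two standard results used above. Fix a smooth $\chi$ with $\chi=1$ on $\{|p|\le1\}$ and $\chi=0$ on $\{|p|\ge2\}$. Put $H^R_i=\chi(p/R)H_i$ and $F^R(x,z,p,A)=F(x,z,\Pi_Rp,A)$, where $\Pi_R$ is the projection onto the ball of radius $R$.

\begin{lemma}\label{lem:flow}
Let $H_i\in C_b^\infty(\R^{2n})$ vanish for $|p|\ge2R$. Let $\alpha\in(0,1)$ and let $\bfeta,\bfzeta\in\mathcal C^{0,\alpha}$ have norms at most $K$. Then \eqref{eq:char} defines a flow of smooth diffeomorphisms, with $Z_{t,s}=Z_{s,t}^{-1}$. For all $s,t\in[0,T]$, $l\ge0$ and $\varphi\in C_b^\infty(\R^{2n})$,
\begin{gather}
\|Z_{s,t}-\mathrm{id}\|_{C_b^l}+\|S_{s,t}\|_{C_b^l}\le C|t-s|^\alpha,\label{eq:A1}\\
\|Z^{\bfeta}_{s,t}-Z^{\bfzeta}_{s,t}\|_{C_b^l}+\|S^{\bfeta}_{s,t}-S^{\bfzeta}_{s,t}\|_{C_b^l}\le C\rho_\alpha(\bfeta,\bfzeta)|t-s|^\alpha,\label{eq:A2}\\
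\|\varphi\circ Z_{s,t}-\varphi-V_j\varphi\,\eta^j_{s,t}\|_{C_b^l}+\|S_{s,t}-G_j\eta^j_{s,t}\|_{C_b^l}\le C|t-s|^{2\alpha}.\label{eq:A3}
\end{gather}
Here $C$ depends only on $\alpha,K,R,l$ and on finitely many $C_b^j$-norms of the $H_i$ and of $\varphi$. Moreover, as one-forms in $(x,p)$,
\begin{equation}\label{eq:A4}
\mathrm dS_{s,t}=P_{s,t}\cdot\mathrm dX_{s,t}-p\cdot\mathrm dx .
\end{equation}
\end{lemma}

\begin{proof}
The derivatives of $(Z,S)$ in the initial point are bounded and solve the variational equations \cite[Chapter 11]{FV}. Adjoin these equations to \eqref{eq:char}, together with those for $\varphi(Z)$ and its derivatives. For the enlarged system, \eqref{eq:A1}--\eqref{eq:A3} are the a priori bound, the local Lipschitz continuity of the It\^o--Lyons map and the Euler estimate of \cite[Chapter 10]{FV}. For a smooth path, both sides of \eqref{eq:A4} vanish at $t=s$ and have time derivative $(D_xH_i\cdot\mathrm dX-P\cdot\mathrm d(D_pH_i))\dot\eta^i$. The general case follows from \eqref{eq:A2}.
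\end{proof}

\begin{lemma}\label{lem:trunc}
Assume \textup{(H1), (F)} and let $w$ be smooth. Equation \eqref{eq:smooth}, with $F^R,H^R_i$ in place of $F,H_i$, satisfies the comparison principle for bounded sub- and supersolutions. For bounded Lipschitz $g$ it has a unique solution $u\in BUC([0,T]\times\R^n)$ with $u(0)=g$, and
\begin{equation}\label{eq:growth}
1+\Lip u(t)\le e^{C(t-s)}(1+\Lip u(s))\qquad\text{for }s\le t,
\end{equation}
where $C$ depends on $R$ and $\|\dot w\|_\infty$.
\end{lemma}

\begin{proof}
After truncation all coefficients are globally Lipschitz, and $\sigma$, $f(x,0,p)$ and $H_i^R$ are bounded. Comparison and existence are then classical \cite{CIL,GGIS}. The same comparison argument, applied to $u(t,x)-u(t,y)$ with the test function $e^{C(t-s)}(1+\Lip u(s))\,\omega-\omega$, where $\omega=(|x-y|^2+\eps^2)^{1/2}$, gives \eqref{eq:growth} as $\eps\to0$.
\end{proof}

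\end{document}
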